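\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\mathcal{H}^{N-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\h}{\mathbf{h}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Sharp interface limit of mixed-diffusion bistable equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the extended Fisher--Kolmogorov equation, that is, the Allen--Cahn model with diffusion operator $\Delta^2-\beta\Delta$. For $\beta\geq\sqrt8$, in every dimension and for arbitrary initial data of bounded energy, we prove that its diffuse interfaces subconverge for all times to an integral Brakke mean curvature flow. Critical points subconverge to stationary integral varifolds. The threshold $\sqrt8$ is optimal for integrality, while rectifiability persists for $\beta>\sqrt2$. The proofs use neither a monotonicity formula nor a parabolic comparison principle.
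\end{abstract}

\section{Introduction}

Our subject is the behavior as $\eps\to0$ of the fourth-order problem
\begin{equation}\label{flow}
\begin{aligned}
\eps^2\partial_tu+\eps^4\Delta^2u-\beta\eps^2\Delta u&=u-u^3&&\text{in }\Omega\times(0,\infty),\\
u=\Delta u&=0&&\text{on }\partial\Omega\times(0,\infty),
\end{aligned}
\end{equation}
where $\Omega\subset\R^N$, $N\geq2$, is a smooth bounded domain and $\beta>0$. This is the \emph{extended Fisher--Kolmogorov} (EFK) equation of Dee and van Saarloos \cite{DS}, observed at distances of order $1/\eps$ and times of order $1/\eps^2$. It is a gradient flow of $J_\eps(u):=\int_\Omega e_\eps(u)\,dx$, where
\[
e_\eps(u):=\frac{\eps^3}{2}|\Delta u|^2+\frac{\beta\eps}{2}|\nabla u|^2+\frac1\eps W(u),\qquad W(s):=\frac14(1-s^2)^2 .
\]
A state of bounded energy is close to the phases $\pm1$ outside a thin set. One would like to know whether this set is a hypersurface, and how it moves.

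For the Allen--Cahn equation, which has no bilaplacian, the answer is classical. The interface moves by mean curvature, even after singularities have formed \cite{ESS}. Ilmanen \cite{I} showed that the energy measures converge to a flow in the sense of Brakke \cite{Br}, Soner \cite{So} treated general initial data, and Tonegawa \cite{T} proved that the multiplicities are integers. Hutchinson and Tonegawa \cite{HT} proved that critical points converge to stationary integral varifolds. R\"oger and Sch\"atzle \cite{RS} allowed a square integrable right-hand side when $N\leq3$; see \cite{Wil} for arbitrary $N$. The classical proofs rest on the comparison principle, or on Modica's inequality \cite{M} and the monotonicity formulas that follow from it. For recent progress on second-order systems and anisotropic equations we refer to \cite{Be,DRP,LT}.

The EFK equation is well understood on the line, see \cite{PT}. If $\beta\geq\sqrt8$, its bounded equilibria match those of the Allen--Cahn equation \cite{vdB}. If $\beta<\sqrt8$, the states $\pm1$ are saddle-foci and there are infinitely many kinks and pulses \cite{KKV}. For $N\geq2$, the $\Gamma$-limit of the energy is a multiple of the perimeter \cite{HPS}, see also \cite{CDFL,FM}, and this describes the limits of minimizers. Bonheure, F\"oldes and Salda\~na \cite{BFS} proved uniqueness, stability and symmetry of positive equilibria for $\beta\geq\sqrt8$, and Bonheure and Hamel \cite{BH} obtained rigidity theorems in $\R^N$ in the same range. The heuristic put forward in \cite{BFS} is that for such $\beta$ the dynamics should be those of the Allen--Cahn equation. However, \eqref{flow} does not preserve order for any $\beta$, and we know of no monotonicity formula for it. We are not aware of any result on the limit of general critical points, or on the limit of \eqref{flow} beyond the first singular time. Here we settle both questions for all $\beta\geq\sqrt8$.

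\medbreak

To state our results, set
\begin{equation}\label{sigma}
\sigma:=\min\Big\{\int_\R\frac{|v''|^2}{2}+\beta\frac{|v'|^2}{2}+W(v)\,ds\ :\ v\in H^2_{loc}(\R),\ v(\pm\infty)=\pm1\Big\}.
\end{equation}
The minimum is attained for every $\beta>0$. For $\beta\geq\sqrt8$ the minimizers are the translates of one odd increasing function $g$, the \emph{kink}, see \cite{PT} and \cite[Section 2]{BH}. In this case we put
\[
\kappa:=\sigma\Big/\int_\R|g'|^2\,ds .
\]
A Radon measure $\mu$ in $\Omega$ is \emph{rectifiable} if $\mu=\theta\,\Hd\llcorner\Sigma$ for a countably $(N-1)$-rectifiable set $\Sigma$ and a function $\theta>0$. It is \emph{integral} if, in addition, $\theta$ is integer valued. It has \emph{mean curvature} $\h$ if $\int\dv_\Sigma X\,d\mu=-\int\h\cdot X\,d\mu$ for all $X\in C^1_c(\Omega;\R^N)$, see \cite{Si}. The symbol $\rightharpoonup$ denotes convergence of Radon measures in $\Omega$, and $\eps$ runs through a sequence tending to zero.

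Let $H:=H^2(\Omega)\cap H^1_0(\Omega)\cap L^4(\Omega)$. Since $J_\eps$ is convex up to a multiple of $\|u\|_{L^2}^2$, each datum in $H$ generates a unique global solution of \eqref{flow} in the sense of $L^2$ gradient flows \cite[Chapter III]{Bz}, and
\begin{equation}\label{dissipation}
J_\eps(u(t))+\int_0^t\!\!\int_\Omega\eps|\partial_tu|^2=J_\eps(u(0))\qquad\text{for all }t\geq0.
\end{equation}
Our main theorem is the fourth-order counterpart of \cite{I,So,T}.

\begin{theorem}\label{thm:flow}
Let $N\geq2$, $\beta\geq\sqrt8$, and let $u_\eps$ solve \eqref{flow} with $u_\eps(0)\in H$ and $J_\eps(u_\eps(0))\leq E_0$. Then, along a subsequence, $e_\eps(u_\eps(t))\rightharpoonup\mu_t$ for every $t\geq0$, and the following hold.
\begin{enumerate}
\item[1)] For almost every $t$ the measure $\mu_t/\sigma$ is integral and has a mean curvature $\h$. Moreover, $\kappa\int_0^\infty\!\int|\h|^2\,d\mu_t\,dt\leq E_0$.
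\item[2)] For all $0\leq t_1<t_2$ and all nonnegative $\varphi\in C^\infty_c(\Omega\times[0,\infty))$,
\begin{equation}\label{brakke}
\int\varphi\,d\mu_t\Big|_{t=t_1}^{t=t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_t\varphi+\kappa\,\nabla\varphi\cdot\h-\kappa\,\varphi|\h|^2\big)\,d\mu_t\,dt .
\end{equation}
Thus $t\mapsto\sigma^{-1}\mu_{t/\kappa}$ is an integral Brakke flow in $\Omega$.
\item[3)] There are sets of finite perimeter $E_t$, with $|E_t\triangle E_s|\leq C|t-s|^{1/2}$, such that $u_\eps(t)\to2\chi_{E_t}-1$ in $L^1(\Omega)$, locally uniformly in $t$. For almost every $t$ one has $\mu_t\geq\sigma\Hd\llcorner\partial^*E_t$ in $\Omega$.
\end{enumerate}
\end{theorem}

The initial data need not be well prepared, or even bounded. The boundary conditions matter only through the bounds provided by \eqref{dissipation}, so they can be replaced, for instance, by periodic ones.

Theorem \ref{thm:flow} is based on an elliptic result, which corresponds to \cite{HT,RS}.

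\begin{theorem}\label{thm:static}
Let $\Omega\subset\R^N$, $N\geq2$, be open, and let $u_\eps\in H^2_{loc}(\Omega)\cap L^4_{loc}(\Omega)$ be weak solutions of
\[
\eps^4\Delta^2u_\eps-\beta\eps^2\Delta u_\eps+W'(u_\eps)=f_\eps\qquad\text{in }\Omega.
\]
Assume that $e_\eps(u_\eps)\rightharpoonup\mu$ and that $\eps^{-3}f_\eps^2$ is bounded in $L^1_{loc}(\Omega)$.
\begin{enumerate}
\item[1)] If $\beta>\sqrt2$, then $\mu$ is rectifiable and $\theta\geq\theta_0(N,\beta)>0$.
\item[2)] If $\beta\geq\sqrt8$, then $\mu/\sigma$ is integral and has a mean curvature $\h$. Moreover, $\eps^{-1}f_\eps\nabla u_\eps\rightharpoonup\h\mu$ and
\begin{equation}\label{willmore}
\kappa\int\varphi|\h|^2\,d\mu\leq\liminf_{\eps\to0}\ \eps^{-3}\!\int\varphi f_\eps^2\,dx\qquad\text{for }0\leq\varphi\in C_c(\Omega).
\end{equation}
In particular, if $f_\eps=0$, then $\mu/\sigma$ is a stationary integral varifold.
\item[3)] If $0<\beta<\sqrt8$, there is such a sequence in $\R^N$ with $f_\eps=0$ and $\mu=\theta\,\Hd\llcorner\{x_N=0\}$, where $\sigma<\theta<2\sigma$.
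\end{enumerate}
\end{theorem}

No minimality, stability or index bound is assumed. As an application we obtain a sharp energy gap for entire solutions. Here $\omega_{N-1}$ is the volume of the unit ball of $\R^{N-1}$.

\begin{corollary}\label{cor:entire}
Let $\beta\geq\sqrt8$ and let $u\in H^2_{loc}\cap L^4_{loc}$ solve $\Delta^2u-\beta\Delta u=u-u^3$ in $\R^N$. Then either $u\equiv\pm1$ or
\[
\liminf_{R\to\infty}R^{1-N}\int_{B_R}e_1(u)\,dx\geq\sigma\,\omega_{N-1}.
\]
\end{corollary}

The proofs have three main steps. First, we replace Modica's inequality by a weaker one, which says that on average the stress tensor has at most one degenerate direction. This is enough to make an entropy of the energy density almost monotone along the heat flow, and density bounds follow. The use of such a renormalized entropy, for measures that satisfy a first-order constraint, is due to De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. We prove from scratch a version that tolerates the higher-order errors present here.

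Second, we show that almost all of the energy is carried by planar kinks. This yields equipartition of energy without any sign information on the discrepancy. Blow-ups at scale $\eps$ are recorded by a translation invariant measure on the set of entire solutions, in the spirit of \cite{AM}. We classify these measures by touching with radial barriers, an idea taken from Savin \cite{Sa}, and counting the contact points with the mass transport principle (cf.\ \cite{BLPS}). Only this step requires $\beta\geq\sqrt8$, through the factorization of the operator used in \cite{BFS,BH}. Integrality then follows by slicing, as in \cite{Al,DRP}.

Third, we pass from the elliptic to the parabolic problem along the lines of Sato \cite{Sato}. A new difficulty is that the energy flux contains third derivatives and is not a multiple of $\partial_tu\,\nabla u$. We show that it becomes one in the limit, after integration in time, and that the factor is $\kappa$.

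Section \ref{sec:aux} collects estimates and identities for weak solutions. The density bounds are proved in Section \ref{sec:density}, and rectifiability in Section \ref{sec:rect}. Sections \ref{sec:apriori} and \ref{sec:symmetry} deal with entire solutions and blow-ups. Integrality and Corollary \ref{cor:entire} are obtained in Section \ref{sec:integrality}, Theorem \ref{thm:flow} in Section \ref{sec:flow}, and the example for $\beta<\sqrt8$ in Section \ref{sec:pulse}.

We leave open the rectifiability for $\beta\leq\sqrt2$, the law of motion past singularities for $\beta<\sqrt8$, and the behavior of the interfaces at $\partial\Omega$.

\section{Auxiliary lemmas}\label{sec:aux}

In this section and the next one, $\eps=1$ and $u\in H^2_{loc}\cap L^4_{loc}$ is a weak solution of
\begin{equation}\label{unit}
\Delta^2u-\beta\Delta u+W'(u)=f,\qquad f\in L^2_{loc}.
\end{equation}
The constants $c,C>0$ depend only on $N$ and $\beta$. Compactly supported functions in $H^2\cap L^4$ are admissible test functions. We set
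\[
m:=\frac{|D^2u|^2}{2}+\beta\frac{|\nabla u|^2}{2}+W(u),\qquad S:=\beta\nabla u\otimes\nabla u+2(D^2u)^2,\qquad Q_{ikj}:=\partial_{ik}u\,\partial_ju .
\]
Note that $S\geq0$, $\tr S\leq4m$ and $|Q|\leq Cm$. For every $u\in H^2_{loc}$ and every cutoff function $\zeta$,
\begin{gather}
|D^2u|^2-|\Delta u|^2=\dv(D^2u\,\nabla u-\Delta u\,\nabla u),\label{null}\\
\int\zeta^2|D^2u|^2\leq2\int\zeta^2|\Delta u|^2+C\int|\nabla\zeta|^2|\nabla u|^2.\label{hessian}
\end{gather}

\subsection{Regularity}

The nonlinearity is supercritical for large $N$, so we rely on integral estimates only. The first one is of the type found in \cite{Bernis}.

\begin{lemma}\label{l:reg}
Solutions of \eqref{unit} satisfy $u\in H^3_{loc}$ and $u^2\in H^1_{loc}$. If the equation holds in $B_2$, then
\begin{gather}
\int_{B_1}m\leq C+C\int_{B_2}f^2,\label{universal}\\
\int_{B_1}\big(|D^3u|^2+u^2|\nabla u|^2\big)\leq C\int_{B_2}\big(|D^2u|^2+|\nabla u|^2+f^2\big).\label{H3}
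\end{gather}
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(B_2;[0,1])$ with $\zeta=1$ in $B_{3/2}$. Testing with $\zeta^8u$ gives
\[
\int\zeta^8\big(|\Delta u|^2+|\nabla u|^2+u^4\big)\leq C\int\big(\zeta^6|\nabla u|^2+\zeta^4u^2+\zeta^8f^2\big).
\]
For $\delta>0$, an integration by parts yields $\int\zeta^6|\nabla u|^2\leq\delta\int\zeta^8|\Delta u|^2+C_\delta\int\zeta^4u^2$. Also, $\zeta^4u^2\leq\delta'\zeta^8u^4+C_{\delta'}$. Together with \eqref{hessian}, this proves \eqref{universal}.

Now let $v:=D_j^\tau u$ be a difference quotient and test with $-D_j^{-\tau}(\zeta^4v)$. Since $v\,D^\tau_j(u^3)\geq\frac34u^2v^2$, we find
\[
\int\zeta^4\big(|\Delta v|^2+u^2v^2\big)\leq C\int_{\spt\zeta}\big(|\nabla v|^2+v^2\big)+C\int_{B_2}f^2 .
\]
Apply \eqref{hessian} to $v$ and let $\tau\to0$ to get \eqref{H3}. The same argument in an arbitrary ball gives the regularity statement.
\end{proof}

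\subsection{The stress tensor}

\begin{lemma}\label{l:stress}
In the sense of distributions, with summation over $i$ and $k$,
\begin{equation}\label{stress}
\partial_i(m\delta_{ij}-S_{ij})=f\,\partial_ju-\partial_i\partial_kQ_{ikj}.
\end{equation}
\end{lemma}

\begin{proof}
For smooth $u$ one has
\begin{align*}
\Delta^2u\,\partial_ju&=\partial_i\partial_kQ_{ikj}-2\partial_i(\partial_{ik}u\,\partial_{jk}u)+\tfrac12\partial_j|D^2u|^2,\\
-\Delta u\,\partial_ju&=-\partial_i(\partial_iu\,\partial_ju)+\tfrac12\partial_j|\nabla u|^2,
\end{align*}
and the weak forms of these identities extend to $H^3_{loc}$. Test \eqref{unit} with $\varphi D_j^\tau u$ and let $\tau\to0$. The cubic term converges because $uD^\tau_ju\to u\,\partial_ju$ weakly in $L^2_{loc}$, by the previous proof. Finally, $W'(u)\partial_ju=\partial_jW(u)$ since $u^2\in H^1_{loc}$.
\end{proof}

An inequality of Modica type would read $\tr S\leq m$, up to a divergence. For our purposes any factor smaller than $2$ will do.

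\begin{lemma}\label{l:trace}
Let $\beta>\sqrt2$. There are $\gamma=\gamma(N,\beta)\in(0,1)$, a vector field $Y$ and a function $Z$, with $|Y|+|Z|\leq Cm$, such that
\[
\tr S\leq(2-2\gamma)m+Cf^2+\dv Y+\Delta Z
\]
in the sense of distributions.
\end{lemma}

\begin{proof}
Write $v_1\preceq v_2$ if $v_1\leq v_2+Cf^2+\dv Y+\Delta Z$ for some $Y,Z$ as above. The function $W_+:=W\chi_{\{|s|>1\}}$ is convex, and $|W'-W_+'|\leq2\sqrt W$. Let $\Delta_\tau:=\sum_jD_j^{-\tau}D_j^\tau$. By convexity, $W'_+(u)\Delta_\tau u\leq\Delta_\tau W_+(u)$. Testing with $-\varphi\Delta_\tau u$, where $\varphi\geq0$, and letting $\tau\to0$, we obtain
\[
|\nabla\Delta u|^2+\beta|\Delta u|^2\leq\big(2\sqrt{W(u)}+|f|\big)|\Delta u|+\Delta\big(\tfrac12|\Delta u|^2+W_+(u)\big).
\]
Fix $b\in(4/\beta^2,2)$. Young's inequality and \eqref{null} give $|D^2u|^2\preceq bW(u)$.

Next, choose a smooth $\vartheta:\R\to[-1,1]$ with $\vartheta(s)=\sign s$ for $|s|\geq\frac12$, and $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ in $B_1$. Then $v:=u-\vartheta(u)\chi(\nabla u)$ satisfies $|v|\leq C\sqrt{W(u)}+|\nabla u|$, and
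\begin{align*}
\dv(v\nabla u)&=|\nabla u|^2-\vartheta'\chi|\nabla u|^2-\vartheta\,\nabla\chi\cdot D^2u\nabla u+v\Delta u\\
&\geq\tfrac12|\nabla u|^2-C\big(W(u)+|D^2u|^2\big).
\end{align*}
It follows that $m\preceq CW(u)$. Therefore
\[
\tr S=2m+|D^2u|^2-2W(u)\preceq2m-(2-b)W(u)\preceq(2-2\gamma)m.\qedhere
\]
\end{proof}

\subsection{Tails}

The next lemma shows that the regions where $m$ is very small carry little energy. Put
\[
a(x):=\Big(\int_{B_1(x)}m\Big)^{1/2}.
\]
If $\{z_j\}$ is a maximal $\frac12$-separated subset of $B_r$, then
\begin{equation}\label{cover}
\Big(\int_{B_r}m\Big)^{1/2}\leq\sum_j\Big(\int_{B_{1/2}(z_j)}m\Big)^{1/2}\leq C\int_{B_{r+1}}a .
\end{equation}

\begin{lemma}\label{l:tail}
If \eqref{unit} holds in $B_{2R}$, with $R\geq1$, then
\[
\int_{B_R}a\leq C\Big(1+\int_{B_{2R}}m+R^{N/2}\|f\|_{L^2(B_{2R})}\Big).
\]
\end{lemma}

\begin{proof}
We claim that there is $\ell=\ell(N,\beta)\geq2$ such that
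\begin{equation}\label{submean}
a(x)\leq\frac12\fint_{B_{\ell+1}(x)}a+C\int_{B_\ell(x)}m+C\|f\|_{L^2(B_\ell(x))}
\end{equation}
whenever $B_{\ell+2}(x)\subset B_{2R}$. Let $x=0$ and $E:=\int_{B_\ell}m$. We may assume that the mean $\bar u$ of $u$ on $B_\ell$ is nonnegative. Then $|\bar u-1|\leq|u-\bar u|+2\sqrt{W(u)}$. By the Poincar\'e inequality, $v:=u-1$ satisfies $\int_{B_\ell}v^2\leq C\ell^2E$. Moreover,
\[
W'(u)v=u(u+1)v^2\geq c\big(W(u)+v^2\big)-C|v|^{2+2/N},
\]
the last term being needed only for $-2\leq u\leq\frac12$.

Let $\omega:=\zeta e^{-\lambda\sqrt{1+|x|^2}}$, where $\lambda\in(0,1)$ and $\zeta$ is a cutoff function between $B_{\ell-1}$ and $B_\ell$. Then $|\nabla\omega|+|D^2\omega|\leq C\lambda\omega+Ce^{-\lambda\ell}$. Test with $\omega v$, write the leading term as $\int D^2v:D^2(\omega v)$, and fix $\lambda=\lambda(N,\beta)$ small. With the Sobolev inequality we arrive at
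\[
a(0)^2\leq\big(C\ell^2e^{-\lambda\ell}+C_\ell E^{1/N}\big)E+C\int_{B_\ell}f^2 .
\]
By \eqref{cover}, $E^{1/2}\leq C\ell^N\fint_{B_{\ell+1}}a$. Choosing $\ell$ large and then $\delta$ small, we obtain \eqref{submean} when $E\leq\delta$. If $E>\delta$, then $a(0)\leq\delta^{-1/2}E$, and the claim is proved.

Integrating \eqref{submean} gives, for $R\leq r\leq2R-\ell-2$,
\[
\int_{B_r}a\leq\frac12\int_{B_{r+\ell+1}}a+C\int_{B_{2R}}m+CR^{N/2}\|f\|_{L^2(B_{2R})}.
\]
We iterate this $\lfloor(R-1)/(\ell+1)\rfloor$ times and conclude with the bound $\int_{B_{2R-1}}a\leq CR^{N/2}(\int_{B_{2R}}m)^{1/2}$.
\end{proof}

\section{Density bounds}\label{sec:density}

Throughout this section $\beta>\sqrt2$. We write $P_t=e^{t\Delta}$, $\Phi(s):=s\log^+s$, and
\[
\cE(x,R):=\int_{B_{3R}(x)}\big(m+R^2f^2+a\big).
\]

\begin{proposition}\label{p:entropy}
Let \eqref{unit} hold in $B_{4R}$, with $R\geq1$. Let $\omega:=\zeta(\cdot/R)^4$, where $\zeta\in C_c^\infty(B_2;[0,1])$ is fixed and equals $1$ in $B_1$. Put $\rho_t:=P_t(\omega m)$ and $\cE:=\cE(0,R)$, and assume that $M:=\int\omega m>0$. Then
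\[
-C\cE\leq\Ent(t):=\int_{\R^N}\rho_t\log(\sqrt t\,\rho_t)\leq M\log\frac{M}{R^{N-1}}+C\cE\qquad\text{for }1\leq t\leq R^2 .
\]
\end{proposition}

\begin{proof}
Write $\rho=\rho_t$, $q:=\nabla\log\rho$ and $A:=P_t(\omega S)/\rho$. Then $A$ takes values in the compact set $\mathcal A$ of nonnegative symmetric matrices of trace at most $4$. Since $\omega m$ has compact support, $\rho$ has Gaussian decay, while $\log\rho$, $A$ and their derivatives grow at most polynomially. This justifies the integrations by parts below. We have
\begin{equation}\label{entprime}
\Ent'(t)=\frac{M}{2t}-\int|q|^2\rho .
\end{equation}

\emph{Step 1. Three integrable errors.} Both $\rho$ and $\rho A$ are caloric, so $(\partial_t-\Delta)(\rho|A|^2)=-2\rho|\nabla A|^2$. Hence
\begin{equation}\label{err1}
\int_1^\infty\!\!\int|\nabla A|^2\rho\leq CM .
\end{equation}
The Cauchy--Schwarz and Jensen inequalities, applied to the heat kernel, give
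\begin{equation}\label{heat}
\int\frac{|D^kP_tv|^2}{\rho}\leq\frac{C}{t^k}\int\frac{v^2}{\omega m}\quad(k=0,1,2),\qquad\int|q|^4\rho\leq\frac{CM}{t^2}.
\end{equation}
By \eqref{stress}, the $j$-th component of $\dv(\omega(mI-S))$ equals
\[
\omega f\partial_ju+(m\delta_{ij}-S_{ij})\partial_i\omega-\partial_{ik}\omega\,Q_{ikj}+2\partial_i(\partial_k\omega\,Q_{ikj})-\partial_i\partial_k(\omega Q_{ikj}).
\]
Since $R^2|\nabla\omega|^2+R^4|D^2\omega|^2\leq C\omega$, we deduce from \eqref{heat} that
\[
\int\frac{|\dv(\rho(I-A))|^2}{\rho}\leq C\cE\,(R^{-2}+t^{-2})\qquad\text{for }1\leq t\leq R^2 .
\]
As $\dv(\rho(I-A))=\rho\,((I-A)q-\dv A)$, this and \eqref{err1} yield
\begin{equation}\label{err2}
\int_1^{R^2}\!\!\!\int|(I-A)q|^2\rho\leq C\cE .
\end{equation}
Let $\mathcal B_t:=\{\tr A>2-\gamma\}$. Multiply the inequality in Lemma \ref{l:trace} by $\omega$ and apply $P_t$. For $1\leq t\leq R^2$ this gives
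\[
\gamma\int_{\mathcal B_t}\rho\leq\big\|P_t(C\omega f^2+\omega\dv Y+\omega\Delta Z)\big\|_{L^1}\leq C\cE\,t^{-1/2}.
\]
By the second estimate in \eqref{heat},
\begin{equation}\label{err3}
\int_1^{R^2}\!\!\!\int_{\mathcal B_t}|q|^2\rho\leq C\cE\int_1^\infty t^{-5/4}\,dt\leq C\cE .
\end{equation}

\emph{Step 2. The degenerate direction.} Let $\lambda_1\geq\lambda_2\geq\dots$ denote the eigenvalues of a symmetric matrix. Fix a smooth function $\chi$ with values in $[0,1]$ and compact support in $\{\lambda_1>\lambda_2\}$, equal to $1$ on $\mathcal A\cap\{\lambda_1-\lambda_2\geq\gamma/2\}$. Let $n$ be $\chi(A)$ times a unit eigenvector of $A$ for $\lambda_1$. Locally $n$ is a smooth vector field, determined up to sign, and $|\nabla n|\leq C|\nabla A|$. All expressions below are even in $n$. We claim that, outside $\mathcal B_t$,
\begin{equation}\label{tangential}
|q|^2-(n\cdot q)^2\leq C|(I-A)q|^2,\qquad|q\cdot(n\cdot\nabla)n|\leq C|(I-A)q|\,|\nabla A| .
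\end{equation}
Indeed, there $\lambda_1+\lambda_2\leq2-\gamma$. If $|n|<1$, then $\lambda_1\leq1-\gamma/4$, and so $|q|\leq C|(I-A)q|$. If $|n|=1$, then $|q-(n\cdot q)n|\leq C|(I-A)q|$ because $\lambda_2\leq1-\gamma/2$. In this case $|n|$ is at its maximum, so $(n\cdot\nabla)n$ is orthogonal to $n$. This proves \eqref{tangential}.

A direct computation shows that
\begin{multline*}
\dv\Big(\rho\big[(n\cdot q)n-(\dv n)n+(n\cdot\nabla)n\big]\Big)\\
=\rho\Big[(n\cdot q)^2+n\cdot(D^2\log\rho)n+2q\cdot(n\cdot\nabla)n-(\dv n)^2+\tr\big((\nabla n)^2\big)\Big].
\end{multline*}
The function $\log\rho+|x|^2/4t$ is convex, being the logarithm of a Laplace transform. Hence $n\cdot(D^2\log\rho)n\geq-1/2t$. Integrating the identity and using \eqref{tangential}, we get
\[
\int|q|^2\rho\leq\frac M{2t}+C\int\big(|\nabla A|^2+|(I-A)q|^2\big)\rho+C\int_{\mathcal B_t}|q|^2\rho .
\]
By \eqref{entprime} and Step 1, $\Ent(s)\leq\Ent(t)+C\cE$ whenever $1\leq s\leq t\leq R^2$.

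\emph{Step 3. The endpoints.} From $\rho_{R^2}\leq MR^{-N}$ we get $\Ent(R^2)\leq M\log(M/R^{N-1})$. For $t=1$, split $\omega m$ among the balls $B_{1/2}(z_j)$ of \eqref{cover}, with $r=2R$. Since $s\log s\geq-2\sqrt s$,
\[
-\Ent(1)\leq2\int\sqrt{\rho_1}\leq C\sum_j\Big(\int_{B_{1/2}(z_j)}m\Big)^{1/2}\leq C\cE.\qedhere
\]
\end{proof}

We deduce a lower and an upper bound for the density ratios.

\begin{corollary}\label{c:density}
Let $R\geq1$. If \eqref{unit} holds in $B_{4R}$, then
\begin{equation}\label{lower}
s\log\frac{R^{N-1}}{s}\leq C\cE(0,R)\qquad\text{for }0<s\leq\int_{B_R}m .
\end{equation}
If \eqref{unit} holds in $B_{8R}$, $\cE:=\cE(0,2R)$ and $1\leq L\leq R/2$, then
\begin{equation}\label{upper}
\int_{B_{R/2}}\Phi\Big(L^{1-N}\int_{B_L(x)}m\Big)dx\leq CL\,\cE\log\big(2+R^{1-N}\cE\big).
\end{equation}
\end{corollary}

\begin{proof}
We keep the notation $\omega,\rho_t,M$. Proposition \ref{p:entropy} gives $M\log(R^{N-1}/M)\leq C\cE(0,R)$. Since $s\leq M$ and $s\log(M/s)\leq M$, we obtain \eqref{lower}.

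Next, tile $\R^N$ by cubes $D$ of diameter $L$ and set $s_D:=\int_D\omega m$. Let $\tilde\rho$ be the convolution of $\omega m$ with the probability density $cL^{-N}e^{-|x|/L}$. Then $|\nabla\log\tilde\rho|\leq1/L$, and $\tilde\rho\geq cL^{-N}s_D$ in $D$. As $\tilde\rho$ and $\rho_{L^2}$ have the same mass, Jensen's inequality gives
\begin{align*}
\Ent(L^2)\geq\int\rho_{L^2}\log(L\tilde\rho)&\geq\int\omega m\log(L\tilde\rho)-CM\\
&\geq\sum_Ds_D\log\frac{s_D}{L^{N-1}}-CM .
\end{align*}
For each cube with $s_D>0$, apply \eqref{lower} in $B_L(x_D)$, where $x_D\in D\cap B_{2R}$. The balls $B_{3L}(x_D)$ have bounded overlap, so the negative terms of the last sum add up to at least $-C\cE$. By Proposition \ref{p:entropy},
\[
\sum_D\Phi(L^{1-N}s_D)\leq CL^{1-N}\cE\log\big(2+R^{1-N}\cE\big).
\]
For $x\in B_{R/2}$ we have $\int_{B_L(x)}m\leq C\max\{s_D:D\cap B_L(x)\neq\emptyset\}$, and each cube is involved only for $x$ in a set of measure at most $CL^N$. Since $\Phi(Cs)\leq C'(s+\Phi(s))$, \eqref{upper} follows.
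\end{proof}

\section{Rectifiability of the limit interface}\label{sec:rect}

Let $u_\eps$, $f_\eps$ and $\mu$ be as in Theorem \ref{thm:static}. The functions
\[
U_{\eps,x}(z):=u_\eps(x+\eps z),\qquad F_{\eps,x}(z):=f_\eps(x+\eps z)
\]
satisfy \eqref{unit}. Given a functional $p(U)$, or a differential expression $p(U)$ evaluated at $z=0$, we write
\[
[p]_\eps(x):=\eps^{-1}p(U_{\eps,x}).
\]
By \eqref{hessian} and \eqref{null}, $[m]_\eps$ is bounded in $L^1_{loc}(\Omega)$ and $[m]_\eps\rightharpoonup\mu$. Along a subsequence, $[S]_\eps\rightharpoonup A\mu$ for a bounded field $A$ of nonnegative symmetric matrices, and $\eps^{-3}f_\eps^2\rightharpoonup\alpha$ for a Radon measure $\alpha$. The identity \eqref{stress} becomes
\begin{equation}\label{stress:eps}
\partial_i[m\delta_{ij}-S_{ij}]_\eps=\eps^{-1}f_\eps\partial_ju_\eps-\eps\,\partial_i\partial_k[Q_{ikj}]_\eps .
\end{equation}
Let $B_{7r}(x)\Subset\Omega$. Lemma \ref{l:tail} gives $\int_{B_{3r}(x)}[a]_\eps\leq C\int_{B_{6r}(x)}[m]_\eps+O(\eps^{1/2})$. Thus $[a]_\eps$ is bounded in $L^1_{loc}(\Omega)$, and the quantity $\cE$ associated with $U_{\eps,x}$ satisfies
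\begin{equation}\label{E:limit}
\limsup_{\eps\to0}\eps^{N-1}\cE(0,r/\eps)\leq C(\mu+r^2\alpha)(B_{7r}(x)),\qquad C=C(N,\beta).
\end{equation}

We need the following criterion of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite[Proposition 3.1]{ADHR}.

\begin{theorem}\label{t:ADHR}
Let $T$ be an $N\times N$ matrix-valued Radon measure whose divergence is a Radon measure. Assume that $dT/d|T|$ has rank at least $N-1$ at $|T|$-almost every point. Then the restriction of $|T|$ to $\{x:\limsup_{r\to0}r^{1-N}|T|(B_r(x))>0\}$ is rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:static} 1)]
By \eqref{lower} and \eqref{E:limit},
\[
\mu(B_r(x))\log\frac{r^{N-1}}{\mu(B_r(x))}\leq C(\mu+r^2\alpha)(B_{7r}(x)).
\]
For $\mu$-almost every $x$, the ratios $\alpha(B_r(x))/\mu(B_r(x))$ and $r^N/\mu(B_r(x))$ remain bounded as $r\to0$. The second bound provides radii $r_k\to0$ with $\mu(B_{7r_k}(x))\leq7^{N+1}\mu(B_{r_k}(x))$. Hence $\mu(B_{r_k}(x))\geq c\,r_k^{N-1}$ for large $k$, where $c=c(N,\beta)$.

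Lemma \ref{l:trace} gives $\tr A\leq2-2\gamma$, so at least $N-1$ eigenvalues of $I-A$ are not smaller than $\gamma$. Thus $T:=(I-A)\mu$ satisfies $c\mu\leq|T|\leq C\mu$. Since $\eps^{-1}|f_\eps\nabla u_\eps|\leq\eps^{-3}f_\eps^2+\eps|\nabla u_\eps|^2$, we see from \eqref{stress:eps} that $\dv T$ is a Radon measure and that
\begin{equation}\label{divT}
\eps^{-1}f_\eps\nabla u_\eps\rightharpoonup\dv T .
\end{equation}
The assertion now follows from Theorem \ref{t:ADHR}.
\end{proof}

Let $\nu$ be a unit normal to $\Sigma$. At $\mu$-almost every $x$, the blow-ups of $T$ converge to $\theta(x)(I-A(x))\Hd\llcorner\nu(x)^\perp$, and $|\dv T|(B_r(x))=O(r^{N-1})$. The limit is therefore divergence free, which means that
\begin{equation}\label{normal}
A\nu=\nu\qquad\mu\text{-almost everywhere}.
\end{equation}

\section{A priori bounds}\label{sec:apriori}

From here to the end of Section \ref{sec:flow} we assume $\beta\geq\sqrt8$. Then
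\[
\mathcal L:=\Delta^2-\beta\Delta+2=(-\Delta+b_1)(-\Delta+b_2),\qquad b_1,b_2>0,
\]
and $2\mathcal L^{-1}=\int_0^\infty\!\int_0^\infty b_1b_2e^{-b_1s-b_2t}P_{s+t}\,ds\,dt$ is the convolution with a radial probability density $K$. This kernel has finite moments, $D^2K\in L^1$, and $K(z)\geq ce^{-|z|^2/4}$. Define the nondecreasing $C^1$ function
\[
G(s):=\tfrac12(3s-s^3)\quad\text{for }|s|\leq1,\qquad G(s):=\sign s\quad\text{for }|s|>1 .
\]
Let $\cX$ be the set of weak solutions of \eqref{unit} in $\R^N$ with $f=0$. The bound below was proved in \cite{BH} under the hypothesis $\|U\|_{L^\infty}<\sqrt{1+\beta^2/2}$, which we cannot assume.

\begin{lemma}\label{l:bound}
Every $U\in\cX$ satisfies $|U|\leq1$ and $U=K*G(U)$. If $|U|\geq\frac12$ everywhere, then $U\equiv\pm1$.
\end{lemma}

\begin{proof}
Let $v:=U-K*G(U)$. By \eqref{universal}, the norm of $v$ in $H^2\cap L^4$ is uniformly bounded on unit balls. The function $\mathcal Lv=3U-U^3-2G(U)$ vanishes where $|U|\leq1$. Where $|U|>1$ it has the sign of $-U$, whereas $v$ has the sign of $U$. Hence $v\,\mathcal Lv\leq0$. With $\omega:=e^{-\lambda\sqrt{1+|x|^2}}$ we get
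\[
0\geq\int\omega\,v\,\mathcal Lv\geq(1-C\lambda)\int\omega\big(|\Delta v|^2+\beta|\nabla v|^2+2v^2\big),
\]
and $v=0$ follows by taking $\lambda$ small. In particular, $U$ is bounded by $1$ and smooth. If $U\geq\frac12$, then $\inf U\geq G(\inf U)$, and so $\inf U=1$ because $G(s)>s$ on $(0,1)$. The case $U\leq-\frac12$ is symmetric.
\end{proof}

Let $\cY$ be the Fr\'echet space $H^3_{loc}(\R^N)\cap L^4_{loc}(\R^N)$. The next lemma implies that $\cX$ is compact in $\cY$. Thus $\cX^*:=\cX\setminus\{\pm1\}$ is locally compact.

\begin{lemma}\label{l:compact}
Let $u_k$ solve \eqref{unit} in $B_{R_k}$ with right-hand side $f_k$, where $R_k\to\infty$ and $f_k\to0$ in $L^2_{loc}$. Then a subsequence converges in $H^3_{loc}\cap L^4_{loc}$ to some $U\in\cX$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:reg}, $u_k$ is bounded in $H^3_{loc}$ and $u_k^2$ is bounded in $H^1_{loc}$. Hence a subsequence converges in $H^2_{loc}\cap L^4_{loc}$ to some $U\in\cX$. The difference $w_k:=u_k-U$ solves \eqref{unit} with right-hand side $f_k-3U^2w_k-3Uw_k^2$, which tends to zero in $L^2_{loc}$ since $|U|\leq1$. It remains to apply \eqref{H3} to $w_k$.
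\end{proof}

\section{One-dimensional symmetry of typical blow-ups}\label{sec:symmetry}

For $\nu\in\mathbb S^{N-1}$ and $s\in\R$, let $g_{\nu,s}(z):=g(\nu\cdot z+s)$. We call these elements of $\cX^*$ \emph{planar kinks}. The equilibria $\pm1$ are hyperbolic, so $1-|g|$ and the derivatives of $g$ decay exponentially. Differentiating $g_{\nu,s}=K*G(g_{\nu,s})$ shows that $g'>0$. Integrating \eqref{stress} twice in one dimension gives
\begin{equation}\label{kink}
\sigma=\int_\R\big(\beta|g'|^2+2|g''|^2\big)\,ds .
\end{equation}
This section is devoted to the following statement.

\begin{theorem}\label{t:kinks}
Let $u_\eps$ and $\mu$ be as in Theorem \ref{thm:static}, and let $\ell\geq1$. Let $\cF$ be a continuous function on $H^3(B_\ell)\cap L^4(B_\ell)$ with $|\cF(U)|\leq C_\cF\int_{B_\ell}(m(U)+|D^3U|^2)$. Then, for $0\leq\varphi\in C_c(\Omega)$,
\begin{equation}\label{principle}
\limsup_{\eps\to0}\int\varphi\,[\cF]_\eps\,dx\leq\frac1\sigma\Big(\int\varphi\,d\mu\Big)\sup_{\nu\in\mathbb S^{N-1}}\int_\R\cF(g_{\nu,s})\,ds .
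\end{equation}
\end{theorem}

Taking $\cF=\fint_{B_1}p$, we see that \eqref{principle} also holds for every continuous differential expression $p$ of order at most three with $|p|\leq C(m+|D^3U|^2)$.

We first show that a large region occupied by one phase is always bordered by an almost planar kink. For $U\in\cX$ let $d(U)$ be the distance from the origin to $\{|U|\leq\frac12\}$.

\begin{lemma}\label{l:touch}
There are $L_0$ and $C_0$, depending only on $N$ and $\beta$, with the following property. If $U\in\cX$, $L\geq L_0$ and $L\leq d(U)<2L$, then there are $\nu\in\mathbb S^{N-1}$, $x_0\in\R\nu$ and $s\in\R$ such that $|x_0|\leq4L$, $|s|\leq C_0$ and
\[
\int K(z)\,\big|G(U(x_0+z))-G(g_{\nu,s}(z))\big|\,dz\leq\frac{C_0}{L}.
\]
\end{lemma}

\begin{proof}
As $g$ and $G$ are odd, we may assume that $U>\frac12$ in $B_L$. For $r\geq1$ let $\psi_r(x):=g(r-|x|)$. We claim that
\begin{equation}\label{barrier}
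|K*G(\psi_r)-\psi_r|\leq C_1/r\qquad\text{in }\R^N .
\end{equation}
If $|x|<r/2$, both terms are within $C/r$ of $1$. If $|x|\geq r/2$, we compare $\psi_r(x+\cdot)$ with a planar kink, which is an exact solution, by means of
\begin{equation}\label{flat}
0\leq|x+z|-|x|-\frac{x\cdot z}{|x|}\leq\frac{|z|^2}{2|x|}.
\end{equation}
This proves \eqref{barrier}. Set $\tau:=16C_1/L$.

For $s\in[\frac12,1]$ one has $1-G(s)\leq\frac58(1-s)$. Hence $v:=1-U$ satisfies $0\leq v\leq\frac58K*v+2K*\chi_{\R^N\setminus B_L}$. The $k$-fold convolution of $K$ has second moment $Ck$. By iteration and Chebyshev's inequality,
\[
1-U\leq C\sum_{k\geq1}(5/8)^k\,\frac{k}{L^2}\leq\frac{C}{L^2}\qquad\text{in }B_{L/2}.
\]
Outside $B_{L/2}$ we have $\psi_{L/4}\leq-1+Ce^{-cL}$. Thus $\inf(U-\psi_{L/4})>-\tau$ if $L_0$ is large. On the other hand, $d(U)<2L$ gives $\inf(U-\psi_{3L})\leq\frac12-g(L)<-\tau$. So there is $r\in(L/4,3L)$ with $\inf(U-\psi_r)=-\tau$. Since $\psi_r\to-1$ at infinity, the infimum is attained at some point $x_0$.

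The functions $v_1:=G(U)-G(\psi_r-\tau)$ and $v_2:=G(\psi_r)-G(\psi_r-\tau)$ are nonnegative. From $K*G(U)(x_0)=\psi_r(x_0)-\tau$ and \eqref{barrier} we obtain
\begin{equation}\label{contact}
K*v_1(x_0)+\tfrac34\tau\leq K*v_2(x_0).
\end{equation}
Now $G'(t)\leq3(1-|t|)^+$, and so $v_2\leq3\tau(1-|\psi_r|+\tau)$. By \eqref{contact}, $K*(1-|\psi_r|)(x_0)\geq\frac18$, which forces $s:=r-|x_0|$ to satisfy $|s|\leq C$. In particular, $L/8\leq|x_0|\leq4L$. Using \eqref{contact} once more,
\[
K*|G(U)-G(\psi_r)|(x_0)\leq K*(v_1+v_2)(x_0)\leq C\tau .
\]
By \eqref{flat}, the lemma follows with $\nu=-x_0/|x_0|$.
\end{proof}

For $U\in\cY$ write $\Theta_L(U):=L^{1-N}\int_{B_L}m(U)$.

\begin{proposition}\label{p:invariant}
Let $\Lambda$ be a translation invariant Radon measure on $\cX^*$ such that
\begin{equation}\label{LlogL}
\int\Phi(\Theta_L)\,d\Lambda\leq C_\Lambda L\qquad\text{for all }L\geq1 .
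\end{equation}
Then $\Lambda$ is the image of $\lambda\otimes ds$ under $(\nu,s)\mapsto g_{\nu,s}$, for a finite measure $\lambda$ on $\mathbb S^{N-1}$.
\end{proposition}

\begin{proof}
Let $\Lambda'$ be the restriction of $\Lambda$ to the complement of the set of planar kinks. It is translation invariant, and we show that it vanishes.

\emph{Step 1. We prove that $\Lambda'(d<L)=o(L)$ as $L\to\infty$.} Fix $C_2$ such that $C_0e^{-|z|^2}\leq C_2K(z+w)$ for all $z$ and all $|w|\leq1$. For $V\in\cX$, let $\mathcal D_L(V)$ be the set of those $\nu\in\mathbb S^{N-1}$ for which
\[
\int e^{-|z|^2}\big|G(V)-G(g_{\nu,s})\big|\,dz\leq\frac{C_2}L\qquad\text{for some }|s|\leq C_0+1 .
\]
The sets $\mathcal N_L:=\{V\in\cX:\mathcal D_L(V)\neq\emptyset\}$ are compact and decrease with $L$. Their intersection consists of planar kinks, as $G$ is injective on $[-1,1]$. Hence $\mathcal N_L\subset\cX^*$ for large $L$, and $\Lambda'(\mathcal N_L)\to0$.

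Since $(G\circ g)'$ has a positive lower bound on bounded intervals, and all norms on affine functions are equivalent, $\mathcal D_L(V)$ has diameter at most $C/L$. Therefore the set
\[
\Gamma_L(V):=\{t\nu:|t|\leq4L,\ \nu\in\mathcal D_L(V)\}+\overline B_1
\]
has volume at most $CL$. It is empty if $V\notin\mathcal N_L$, and the relation $x\in\Gamma_L(V)$ is closed.

Let $L\geq L_0$ and $L\leq d(U)<2L$. By Lemma \ref{l:touch}, $x\in\Gamma_L(U(x+\cdot))$ for every $x\in B_1(x_0)$. Tonelli's theorem and the invariance of $\Lambda'$ give
\begin{align*}
|B_1|\,\Lambda'(L\leq d<2L)&\leq\int_{\R^N}\Lambda'\{U:x\in\Gamma_L(U(x+\cdot))\}\,dx\\
&=\int_{\R^N}\Lambda'\{V:x\in\Gamma_L(V)\}\,dx\leq CL\,\Lambda'(\mathcal N_L)=o(L).
\end{align*}
The set $\{d\leq L_0\}$ is compact in $\cX^*$, so it has finite measure. Summing over dyadic values of $L$ completes this step.

\emph{Step 2. Conclusion.} The set $\{|U|\leq\frac12\}$ meets $B_L$ only if $d(U)<L$. By invariance,
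\[
\int_{\{d<L\}}\Theta_L\,d\Lambda'\geq\frac{W(\frac12)}{L^{N-1}}\int\big|B_L\cap\{|U|\leq\tfrac12\}\big|\,d\Lambda'=cL\,\Lambda'\big(|U(0)|\leq\tfrac12\big).
\]
For every $k>1$ we have $\Theta_L\leq k+\Phi(\Theta_L)/\log k$, so the left-hand side is at most $k\,o(L)+C_\Lambda L/\log k$. Letting $L\to\infty$ and then $k\to\infty$ gives $\Lambda'(|U(0)|\leq\frac12)=0$. By invariance and continuity, $\Lambda'$-almost every $U$ satisfies $|U|\geq\frac12$ everywhere. Thus $\Lambda'=0$, by Lemma \ref{l:bound}.

We may now regard $\Lambda$ as a Radon measure on $\mathbb S^{N-1}\times\R$ which is invariant under $(\nu,s)\mapsto(\nu,s+\nu\cdot z)$ for all $z$. Then $\nu_j\partial_s\Lambda=0$ for each $j$. Hence $\partial_s\Lambda=0$, and $\Lambda$ is a product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kinks}]
Here the constants may depend on the sequence, on $\varphi$ and on $\cF$. We pass to a subsequence realizing the upper limit, and fix an open set $\Omega'$ with $\spt\varphi\subset\Omega'\Subset\Omega$. After multiplying $u_\eps$ by a cutoff function equal to $1$ near $\overline{\Omega'}$, we may regard $U_{\eps,x}$ as an element of $\cY$. Let
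\[
O_\eps:=\Big\{x\in\Omega':\int_{B_{|\log\eps|}}F_{\eps,x}^2\,dz>\eps\Big\}.
\]
Then $|O_\eps|\leq C\eps^2|\log\eps|^N=o(\eps)$. By Lemma \ref{l:compact}, the distance from $U_{\eps,x}$ to $\cX$ tends to zero uniformly for $x\in\Omega'\setminus O_\eps$.

Let $\mathcal V$ be an open neighborhood of $\{\pm1\}$ in $\cY$. There is $k$ such that $\int_{B_k}m(U)>1/k$ for all $U$ near the compact set $\cX\setminus\mathcal V$. The energy bound then gives
\begin{equation}\label{tight}
|\{x\in\Omega':U_{\eps,x}\notin\mathcal V\}|=O(\eps).
\end{equation}
Push the measure $\eps^{-1}\varphi\,dx$ on $\Omega'\setminus O_\eps$ forward to $\cX$, by a Borel choice of a point nearest to $U_{\eps,x}$. By \eqref{tight}, a subsequence of these measures converges on $\cX^*$ to a Radon measure $\Lambda$, and
\begin{equation}\label{vague}
\int_{\Omega'\setminus O_\eps}\varphi\,[\mathcal G]_\eps\,dx\to\int\mathcal G\,d\Lambda
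\end{equation}
for every continuous $\mathcal G:\cY\to\R$ that vanishes near $\pm1$. The measure $\Lambda$ is translation invariant. This follows by applying \eqref{vague} to bounded $\mathcal G$ and using $U_{\eps,x}(z+\cdot)=U_{\eps,x+\eps z}$, the uniform continuity of $\varphi$, \eqref{tight}, and $|O_\eps|=o(\eps)$.

Take $\mathcal G=\Phi(\Theta_L)$ and cover $\spt\varphi$ by finitely many small balls. By \eqref{upper} and \eqref{E:limit}, condition \eqref{LlogL} holds. Thus $\Lambda$ has the form given in Proposition \ref{p:invariant}.

It remains to extend \eqref{vague} to $\cF$. Let $b(U):=\int_{B_{\ell+2}}m(U)$. By Lemma \ref{l:reg},
\[
|\cF(U_{\eps,x})|\leq Cb(U_{\eps,x})+C\int_{B_{\ell+2}}F_{\eps,x}^2\leq C+C\int_{B_{\ell+4}}F_{\eps,x}^2 .
\]
The second bound shows that $\int_{O_\eps}|[\cF]_\eps|\to0$. Next, $[\sqrt b]_\eps$ is bounded in $L^1(\Omega')$, by \eqref{cover} and the bound on $[a]_\eps$. So the first bound shows that the set $\{x:b(U_{\eps,x})\leq\eta\}$ contributes at most $C\sqrt\eta+o(1)$ to $\int_{\Omega'}|[\cF]_\eps|$. We multiply $\cF$ by a continuous cutoff function of $b/\eta$, apply \eqref{vague}, and let $\eta\to0$. This gives
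\[
\int\varphi\,[\cF]_\eps\,dx\to\int_{\mathbb S^{N-1}}\int_\R\cF(g_{\nu,s})\,ds\,d\lambda(\nu).
\]
The same formula for $\fint_{B_1}m$ reads $\int\varphi\,d\mu=\sigma\lambda(\mathbb S^{N-1})$, and \eqref{principle} follows.
\end{proof}

\section{Integrality of the limit interface}\label{sec:integrality}

\begin{proof}[Proof of Theorem \ref{thm:static} 2)]
We use the notation of Section \ref{sec:rect}. It suffices to argue along subsequences, because $\mu$ determines $\h$.

\emph{Step 1. Mean curvature.} Apply Theorem \ref{t:kinks} to $\pm(\tr S-m)$ and to $\pm(\kappa|\nabla U|^2-m)$. By \eqref{kink} and the definition of $\kappa$,
\[
\tr A=1,\qquad\kappa\,\eps|\nabla u_\eps|^2\rightharpoonup\mu .
\]
Since $A\geq0$, \eqref{normal} now gives $A=\nu\otimes\nu$. So $I-A$ is the projection onto the tangent plane of $\Sigma$. For $X\in C_c(\Omega;\R^N)$ and $\varphi\geq0$, \eqref{divT} and the Cauchy--Schwarz inequality imply
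\[
\Big|\int\varphi X\cdot d(\dv T)\Big|^2\leq\Big(\liminf_{\eps\to0}\eps^{-3}\!\int\varphi f_\eps^2\Big)\,\frac1\kappa\int\varphi|X|^2\,d\mu .
\]
Hence $\dv T=\h\mu$ with $\h\in L^2_{loc}(\mu)$, and \eqref{willmore} holds.

\emph{Step 2. Almost all lines carry the same energy.} At $\mu$-almost every point $x$, the measure $\mu$ has a tangent plane with multiplicity $\theta=\theta(x)$, and $\alpha(B_r(x))=O(r^{N-1})$. We must show that $\theta\in\sigma\mathbb N$. Rescaling by $r$ replaces $\eps$ by $\eps/r$, and multiplies $\mu$ by $r^{1-N}$ and $\alpha$ by $r^{3-N}$. After a rotation and a diagonal argument we may therefore assume that
\[
\Omega=B_4,\qquad\mu=\theta\,\Hd\llcorner\{x_N=0\},\qquad\alpha=0 .
\]
Let $j<N$. By Step 1, $[S_{jj}]_\eps\to0$ in $L^1_{loc}$. Since $|S_{ij}|+|Q_{ikj}|\leq C\sqrt{mS_{jj}}$, the same is true of $[S_{ij}]_\eps$ and $[Q_{ikj}]_\eps$.

Let $\varrho\geq0$ be a radial mollifier supported in $B_1$, and put $\bar m(U):=\int\varrho\,m(U)$. Then $[\bar m]_\eps$ is the mollification of $[m]_\eps$ at scale $\eps$. Take $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$. On the unit ball $B'$ of $\R^{N-1}$ define
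\[
\theta_\eps(x'):=\int\chi(x_N)\,[\bar m]_\eps(x',x_N)\,dx_N .
\]
Clearly $\theta_\eps\rightharpoonup\theta$. Mollify \eqref{stress:eps} at scale $\eps$, letting the operator $\eps\partial_k$ fall on the mollifier, and integrate against $\chi$. We find $\nabla\theta_\eps=\dv X_\eps+Y_\eps$, where $X_\eps,Y_\eps\to0$ in $L^1(B')$.

This implies that $\theta_\eps\to\theta$ in measure, by the argument of Allard \cite{Al}, which we recall. For $\zeta\in C_c^\infty(B')$,
\[
\zeta\theta_\eps=\Delta^{-1}\dv\dv(\zeta X_\eps)+\Delta^{-1}\dv\big(\zeta Y_\eps-X_\eps\nabla\zeta+\theta_\eps\nabla\zeta\big).
\]
The first term tends to zero in distributions and, by the weak $(1,1)$ inequality, in measure. The second is precompact in $L^1_{loc}$, so it converges to $\zeta\theta$ in $L^1_{loc}$.

\emph{Step 3. Counting the kinks on a line.} The function $m_0(s):=\bar m(g_{\nu,s})$ does not depend on $\nu$. It is positive, even and continuous, it vanishes at infinity, and its integral is $\sigma$. Let $s_*$ be its largest maximum point. Given $\eta>0$, choose $\ell\geq s_*+2$ with $\int_{|s|>\ell}m_0<\eta$. Then choose $0<\delta<\eta/(2\ell+2)$ such that
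\begin{equation}\label{gap}
m_0(s_*)-m_0(s_*+t)>2\delta\qquad\text{for }1\leq t\leq2\ell+2 .
\end{equation}
Set
\[
D(U):=\max_{|t|\leq4\ell}\big|\bar m(U(te_N+\cdot))-m_0(t)\big|,\qquad\tilde D(U):=\min_{|t|\leq\ell}D(U(te_N+\cdot)),
\]
and call $x$ a \emph{center} if $D(U_{\eps,x})<\delta$. By \eqref{gap}, two centers on the same vertical line are at distance less than $\eps$ or more than $(2\ell+2)\eps$. Consider
\[
\cF(U):=\bar m(U)\min\{1,\tilde D(U)/\delta\}-k\sum_{j<N}\int\varrho\,|\partial_jU|^2 .
\]
If $\nu=\pm e_N$, then $\tilde D(g_{\nu,s})=0$ for $|s|\leq\ell$, so the first term has integral less than $\eta$ along $s\mapsto g_{\nu,s}$. By continuity this persists for $\nu$ near $\pm e_N$. Thus, if $k$ is large, $\int\cF(g_{\nu,s})\,ds\leq\eta$ for all $\nu$.

Let $Z_\eps$ be the set of $x\in B'\times(-1,1)$ such that either $|x_N|>\frac14$, or there is no center within distance $\ell\eps$ of $x$ on its vertical line. The second term of $\cF$ does not contribute as $\eps\to0$. So Theorem \ref{t:kinks} gives $\limsup\int_{Z_\eps}[\bar m]_\eps\leq C\eta$, with $C$ independent of $\eta$. By Step 2, for small $\eps$ there is $x'\in B'$ with
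\[
|\theta_\eps(x')-\theta|<\eta,\qquad\int\chi_{Z_\eps}[\bar m]_\eps(x',x_N)\,dx_N\leq C\eta .
\]
On the line over $x'$ choose a maximal $\eps$-separated family of centers with $|x_N|\leq\frac13$, and let $n$ be its cardinality. The intervals of half-length $(\ell+1)\eps$ around these centers are disjoint, and they cover $(\{x'\}\times(-1,1))\setminus Z_\eps$. The integral of $[\bar m]_\eps$ over each of them is within $2\eta$ of $\sigma$. Therefore $|\theta-n\sigma|\leq C\eta(1+n)$. It follows that $n$ stays bounded as $\eta\to0$, and hence $\theta\in\sigma\mathbb N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
Let $u\not\equiv\pm1$ and write $\Theta_R=\Theta_R(u)$. After a translation, $\Theta_1>0$. By \eqref{lower} and Lemma \ref{l:tail}, there is $C$, depending on $u$, such that
\[
\Theta_R\log(1/\Theta_R)\leq C\,\Theta_{6R}\qquad\text{for }R\geq1 .
\]
Also $\Theta_R\leq6^{N-1}\Theta_{6R}$. Hence, for small $\vartheta>0$, the inequality $\Theta_{6R}\leq\vartheta$ implies $\Theta_R\leq\vartheta$. If moreover $\vartheta<\min_{[1,6]}\Theta_R$, we conclude that $\Theta_R>\vartheta$ for all $R\geq1$.

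Suppose that the lower limit in the statement is finite and is attained along $R=1/\eps$. By Theorem \ref{thm:static}, the energies of $u(\cdot/\eps)$ subconverge in $B_1$ to $\mu$, where $\mu/\sigma$ is a stationary integral varifold. We have just shown that $0\in\spt\mu$. The monotonicity formula for varifolds \cite{Si} gives $\mu(B_1)\geq\sigma\omega_{N-1}$.
\end{proof}

\section{Motion by mean curvature}\label{sec:flow}

Let $u_\eps$ be as in Theorem \ref{thm:flow}. For almost every $t$, the function $u_\eps(t)$ solves the elliptic equation with $f_\eps=-\eps^2\partial_tu_\eps$; we discard the other times. By \eqref{dissipation},
\[
w_\eps(t):=\int_\Omega\eps|\partial_tu_\eps|^2=\eps^{-3}\int_\Omega f_\eps^2\qquad\text{satisfies}\qquad\int_0^\infty w_\eps\,dt\leq E_0 .
\]
By \eqref{hessian} and \eqref{H3}, for $\Omega'\Subset\Omega$ and small $\eps$,
\begin{equation}\label{H3:eps}
\int_{\Omega'}\big[m+|D^3U|^2\big]_\eps\,dx\leq C\big(1+\eps^2w_\eps(t)\big).
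\end{equation}
Let $j(U):=\beta\nabla U-2\nabla\Delta U$. For $\varphi\in C_c^\infty(\Omega\times[0,\infty))$, the function $t\mapsto\int\varphi\,e_\eps(u_\eps)$ is absolutely continuous, and
\begin{equation}\label{local:energy}
\frac d{dt}\int\varphi\,e_\eps=\int\Big(\partial_t\varphi\,e_\eps-\eps\varphi|\partial_tu_\eps|^2-\eps\,\partial_tu_\eps\nabla\varphi\cdot[j]_\eps+\eps^3\partial_tu_\eps\Delta\varphi\,\Delta u_\eps\Big).
\end{equation}
To justify this, let $\varphi\geq0$ be independent of $t$. The functional $v\mapsto\int\varphi\,(e_\eps(v)+v^2/2\eps)$, restricted to a closed ball of $H$ that contains the orbit, is convex and lower semicontinuous in $L^2(\Omega)$. At $u_\eps(t)$ it has the subgradient
\[
-\eps\varphi\,\partial_tu_\eps-\eps\nabla\varphi\cdot[j]_\eps+\eps^3\Delta\varphi\,\Delta u_\eps+\varphi u_\eps/\eps,
\]
which is square integrable over bounded time intervals by \eqref{H3:eps}. So the chain rule \cite[Lemme 3.3]{Bz} applies. General $\varphi$ are reached by linearity and approximation by sums of products.

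The next lemma identifies the flux in \eqref{local:energy}.

\begin{lemma}\label{l:flux}
For $X\in C_c^\infty(\Omega\times[0,\infty);\R^N)$ and $0\leq t_1<t_2$,
\[
\lim_{\eps\to0}\int_{t_1}^{t_2}\!\!\int\eps\,\partial_tu_\eps\,X\cdot\big([j]_\eps-\kappa\nabla u_\eps\big)=0 .
\]
\end{lemma}

\begin{proof}
At $U=g_{\nu,s}$ the expression $j(U)-\kappa\nabla U$ equals $k(s)\nu$, where $k:=(\beta-\kappa)g'-2g'''$. By \eqref{kink}, $\int kg'=0$. Given $\eta>0$, choose $k_0\in C_c^\infty(\R)$ with $\int k_0g'=0$ and $\|k-k_0\|_{L^2}\leq\eta$. The formula $\psi(g(s)):=\int_{-\infty}^sk_0g'$ defines $\psi\in C^\infty_c(-1,1)$, and $\psi'(g)=k_0$. Take $n\in C_c^\infty(\R^N;\R^N)$ such that $n(\xi)=\xi/|\xi|$ whenever $|\xi|$ is near the compact set $g'(g^{-1}(\spt\psi))\subset(0,\infty)$. Put
\[
j^0(U):=\psi'(U)\,n(\nabla U)-\dv\big(\psi(U)\,Dn(\nabla U)\big).
\]
Then $|j^0|^2\leq C_\eta m$. On a planar kink, $\psi(U)Dn(\nabla U)$ is a function of $\nu\cdot z$ times $I-\nu\otimes\nu$, so it is divergence free. Hence $j^0(g_{\nu,s})=k_0(s)\nu$.

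Abbreviate $\psi=\psi(u_\eps)$ and $n=n(\eps\nabla u_\eps)$. After mollifying $u_\eps$ in space and passing to the limit, we obtain
\[
\int\psi\,X\cdot n\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(\psi\,\partial_tX\cdot n+\eps\,\partial_tu_\eps\,X\cdot[j^0]_\eps-\eps\,\partial_tu_\eps\,\psi\,DX:Dn\Big).
\]
At each time the set $\{u_\eps\in\spt\psi\}$ has measure $O(\eps)$. Therefore
\begin{equation}\label{j0}
\int_{t_1}^{t_2}\!\!\int\eps\,\partial_tu_\eps\,X\cdot[j^0]_\eps=O(\eps).
\end{equation}

Now let $p:=|j-\kappa\nabla U-j^0|^2$, and let $\Omega'\Subset\Omega$ contain the spatial support of $X$. We have $\int p(g_{\nu,s})\,ds\leq\eta^2$ for all $\nu$. Fix $M>0$. Theorem \ref{t:kinks} applies to a subsequence of any sequence $u_\eps(t_\eps)$ with $w_\eps(t_\eps)\leq M$. Thus
\[
\limsup_{\eps\to0}\ \sup_{\{t\,:\,w_\eps(t)\leq M\}}\int_{\Omega'}[p]_\eps\,dx\leq E_0\eta^2/\sigma .
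\]
By \eqref{H3:eps}, the remaining times contribute at most $C_\eta(M^{-1}+\eps^2)$ to $\int\!\!\int_{\Omega'}[p]_\eps$. Letting $\eps\to0$ and then $M\to\infty$, we get $\limsup\int_{t_1}^{t_2}\!\int_{\Omega'}[p]_\eps\leq C\eta^2$, with $C$ independent of $\eta$. By \eqref{j0} and the Cauchy--Schwarz inequality, the integral in the statement is at most $C\eta+o(1)$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $\varphi\in C_c^\infty(\Omega)$. By \eqref{local:energy} and \eqref{H3:eps}, the functions $t\mapsto\int\varphi\,e_\eps(u_\eps(t))$ have uniformly bounded variation on bounded intervals. Helly's theorem and a diagonal argument give a subsequence such that $e_\eps(u_\eps(t))\rightharpoonup\mu_t$ for all $t\geq0$. By Fatou's lemma, $\int_0^\infty\liminf_\eps w_\eps\,dt\leq E_0$. Claim 1) then follows from Theorem \ref{thm:static} 2).

Let $\varphi$ be as in claim 2), and set
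\[
b_\eps(t):=-\int\big(\eps\varphi|\partial_tu_\eps|^2+\kappa\,\eps\,\partial_tu_\eps\nabla u_\eps\cdot\nabla\varphi\big)\,dx .
\]
The last term of \eqref{local:energy} is bounded by $C\eps\sqrt{w_\eps}$. By Lemma \ref{l:flux} with $X=\nabla\varphi$,
\begin{equation}\label{limit:energy}
\int\varphi\,d\mu_t\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\partial_t\varphi\,d\mu_t\,dt=\lim_{\eps\to0}\int_{t_1}^{t_2}b_\eps\,dt .
\end{equation}
Since $|\nabla\varphi|^2\leq C\varphi$, we have $b_\eps\leq C$. Hence, for $\eta>0$, Fatou's lemma bounds the right-hand side of \eqref{limit:energy} by
\[
\eta E_0+\int_{t_1}^{t_2}\limsup_{\eps\to0}\,(b_\eps-\eta w_\eps)\,dt .
\]
Fix a time $t$ at which this upper limit is not $-\infty$. Along a subsequence that realizes it, $w_\eps(t)$ is bounded. By Theorem \ref{thm:static} 2), $-\eps\,\partial_tu_\eps\nabla u_\eps\rightharpoonup\h\mu_t$ along this subsequence, and
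\[
\limsup_{\eps\to0}\,(b_\eps-\eta w_\eps)(t)\leq\kappa\int\big(\nabla\varphi\cdot\h-\varphi|\h|^2\big)\,d\mu_t .
\]
The right-hand side does not depend on the subsequence. Letting $\eta\to0$ proves \eqref{brakke}.

For claim 3), let $\Psi(s):=3\int_0^s\sqrt W$, so that $\Psi(\pm1)=\pm1$. Then
\[
|\nabla\Psi(u_\eps)|\leq Ce_\eps(u_\eps),\qquad\|\Psi(u_\eps(t))-\Psi(u_\eps(s))\|_{L^1}\leq CE_0|t-s|^{1/2}.
\]
Moreover, $|\Psi(s)-s|\leq C(\sqrt{W(s)}+W(s))$ and $\int W(u_\eps)\leq\eps E_0$. The Arzel\`a--Ascoli theorem gives the convergence of $u_\eps$, the H\"older bound, and $\Hd\llcorner\partial^*E_t\leq C\mu_t$ in $\Omega$. If $\mu_t/\sigma$ is integral, then $\partial^*E_t$ is contained, up to a null set, in the set where $\theta\geq\sigma$. This proves the last assertion.
\end{proof}

\section{Failure of integrality below the threshold}\label{sec:pulse}

Pulses are known to exist for $\beta<\sqrt8$, see \cite{KKV,PT}. We construct one whose energy can be located.

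\begin{proof}[Proof of Theorem \ref{thm:static} 3)]
Let $0<\beta<\sqrt8$ and let $v_0$ be a minimizer in \eqref{sigma}. It lies on the stable manifold of the saddle-focus $1$, so $v_0-1$ changes sign infinitely often. Hence $v_0(s_0)>1$ and $v_0'(s_0)=0$ for some $s_0$. Comparison with $v_0(s_0+\cdot)$ shows that
\[
\sigma':=\inf\Big\{\int_{-\infty}^0e_1(v)\,ds\ :\ v(-\infty)=-1,\ v(0)\geq1,\ v'(0)=0\Big\}<\sigma .
\]
A minimizing sequence $v_k$ subconverges, weakly in $H^2_{loc}$ and strongly in $C^1_{loc}$, to a function $v$ with energy at most $\sigma'$. As the energy is finite, $(v,v')$ tends to $(1,0)$ or to $(-1,0)$ at $-\infty$.

Suppose that $(v(s),v'(s))$ is within a small distance $\delta$ of $(1,0)$ for some $s\leq0$. For large $k$ we can continue $v_k|_{(-\infty,s]}$ to a competitor in \eqref{sigma} at an additional cost $C\delta^2$. Thus $\sigma\leq\sigma'+C\delta^2$. Consequently $(v,v')$ stays away from $(1,0)$, so $v(-\infty)=-1$ and $v(0)>1$.

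It follows that $v$ attains $\sigma'$ and that the constraint $v(0)\geq1$ is inactive. Hence $v''''-\beta v''=v-v^3$, with the natural boundary condition $v'''(0)=0$. The even extension of $v$ is a solution on $\R$, and its energy is $\theta:=2\sigma'<2\sigma$. On the other hand, $v$ vanishes at some $s_1<0$, and the odd reflection of $v|_{(-\infty,s_1]}$ about $s_1$ is admissible in \eqref{sigma}. Therefore $\theta>2\int_{-\infty}^{s_1}e_1(v)\geq\sigma$. The functions $u_\eps(x):=v(x_N/\eps)$ have the required properties.
\end{proof}

\end{document}
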